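\documentclass[a4paper,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\calclayout
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Av}{\mathbb{E}}
\DeclareMathOperator{\gal}{Gal}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Exceptions to Greenberg's conjecture]{Greenberg's conjecture for real quadratic fields at $p=2$: saving a power of the logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Greenberg's conjecture predicts that the $2$-class numbers are bounded in the cyclotomic $\Z_2$-extension of a real quadratic field $\Q(\sqrt f)$. We prove that it fails for at most $O(X/(\log X)^{\delta})$ squarefree integers $f\le X$, with an absolute $\delta>0$. Among the $f$ with exactly $r$ prime factors, the proportion of failures is exponentially small in $r$. The analytic input is the recently established zero-free half-plane for Dedekind zeta functions.
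\end{abstract}

\maketitle

\section*{Introduction}

Let $f>1$ be a squarefree integer and let
\[ \Q(\sqrt f)=F_0\subset F_1\subset F_2\subset\dots\subset F_\infty \]
be the cyclotomic $\Z_2$-extension. By the theorems of Iwasawa \cite{Iwa59} and Ferrero--Washington \cite{FW79}, the $2$-part of the class number of $F_n$ equals $2^{\lambda n+\nu}$ for large $n$. Greenberg \cite{Gre76} conjectured that $\lambda=0$. We call $f$ \emph{exceptional} if $\lambda\neq0$.

Pagani \cite{Pag22} computed that no $f<10^4$ is exceptional, and Fukuda, Komatsu, Kumakawa and Sasaki \cite{FKKS26} extended this to $f<10^6$. Infinite families defined by congruences and residue symbols are treated in \cite{OT97}, \cite{Miz04}, \cite{FK05} and \cite{Sai26}, among others. Ozaki and Saito \cite{OS26} found such families with any number of prime factors. Koymans and Pagano \cite{KP22} listed as an open problem the statement that the exceptional $f$ have density zero. We prove a stronger, quantitative statement.

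\begin{thmA}
There is an absolute constant $\delta>0$ such that the number of exceptional $f\le X$ is $O(X/(\log X)^\delta)$.
\end{thmA}

It follows from the next result. This one also applies when the number of prime factors is fixed, that is, inside families of density zero.

\begin{thmB}
There are absolute constants $C_0,c_0>0$ with the following property. If $1\le r\le 2\log\log X$, then among the odd squarefree $f\le X$ with exactly $r$ prime factors, the proportion of exceptional ones is at most $C_0e^{-c_0r}$.
\end{thmB}

For comparison, Smith's bound \cite{Smi22} for the analogous set of quadratic twists of an elliptic curve, those of $2^\infty$-Selmer corank at least two, has the form $X\exp(-c\sqrt{\log\log\log X})$. We do not prove the conjecture for every $f$; the limits of the argument are discussed in Section \ref{S6}.

Both theorems use one recent result. Building on \cite{Ope26}, Cureton and Thorner \cite{CT26} proved that no Dedekind zeta function vanishes in $\operatorname{Re}s>31/32$; see also \cite{Liu26}. We need it only through the Chebotarev estimate \eqref{cheb}.

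We attach to $f$ a matrix of Fox derivatives over $\Z_2[[T]]$, as in the theory of arithmetic link groups \cite{HMM05}, \cite{Miz17}. If $f$ is exceptional, this matrix lies on a certain hypersurface. We reveal the matrix one binary digit at a time and show that each digit halves, on average, the local degree of the hypersurface. This is in the spirit of Oesterl\'e's count of points modulo $p^n$ \cite{Oes82}. The idea of controlling a high digit by summing over a cube of twists is Smith's \cite{Smi22}. The reciprocity law we need is a form of the cyclic symmetry of Milnor invariants, related to the higher R\'edei reciprocity used in \cite{KP22}.

There are two main difficulties. First, only a part of each digit can be shown to be equidistributed, so the other part must be shown not to matter. Second, the equidistributed part has a symmetry, an obstacle already pointed out in \cite{KP22}. We break it with the primes congruent to $3$ modulo $4$ when $|T|^2\le|2|$, and with the involution $1+T\mapsto(1+T)^{-1}$ otherwise.

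Section \ref{S1} constructs the matrix. Sections \ref{S2} and \ref{S3} study the hypersurface. Section \ref{S4} proves the equidistribution, and Section \ref{S5} deduces the theorems. The reciprocity law is proved in the appendix.

\section{A matrix that detects exceptional fields}\label{S1}

The fields $\Q(\sqrt f)$ and $\Q(\sqrt{2f})$ have the same cyclotomic $\Z_2$-extension, so we assume that $f>1$ is odd. Let $P$ be the set of its prime factors and $r=\#P$. For an odd prime $p$ put
\[ a_p=\tfrac{p-1}2\bmod 2,\qquad b_p=\tfrac{p^2-1}8\bmod 2,\qquad e_p=2^{v_2(p^2-1)-3}. \]
Thus $b_p=1$ exactly when $e_p=1$. For $p\ne p'$ let $[p,p']\in\F_2$ be $0$ if $p'$ is a square modulo $p$, and $1$ otherwise. Then $[p,p']+[p',p]=a_pa_{p'}$.

Fix a finite set $\Sigma\supset P$ of odd primes. Let $G$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $\Sigma\cup\{2,\infty\}$, and let $\theta:G\to\Z_2^\times$ be the cyclotomic character. Fix a complex conjugation $c$, and an element $x$ with $\theta(x)=5$ that fixes $\sqrt p$ for all $p\in\Sigma$. A \emph{marking} is a choice, for each $p\in\Sigma$, of a decomposition group, of a generator $\tau_p$ of its inertia subgroup, and of a Frobenius lift $\sigma_p$ in it that fixes $\sqrt p$.

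Let $\Phi$ be the free pro-$2$ group on the letters $c,x,\tau_p$ and let $\mathcal R$ be the kernel of $\Phi\to G$. Lift each $\sigma_p$ to $\Phi$ and put
\[ r_\infty=c^2,\qquad r_p=\sigma_p\tau_p\sigma_p^{-1}\tau_p^{-p}. \]
The maximal pro-$2$ quotient of $\gal(\overline\Q_2|\Q_2)$ has a minimal presentation with three generators and one relator. Lift the images of the generators to $g_1,g_2,g_3\in\Phi$, and let $r_2\in\mathcal R$ be the relator evaluated at these lifts. The following is standard; see \cite[Chapter 11]{Koc02} and \cite[Chapters VIII and X]{NSW08}.

\begin{proposition}\label{pres}
The map $\Phi\to G$ is surjective. The elements $r_v$, for $v\in\Sigma\cup\{\infty\}$, form a basis of $\mathcal R/\mathcal R^2[\mathcal R,\Phi]$, and $r_2$ is their sum. In particular they generate $\mathcal R$ as a closed normal subgroup.
\end{proposition}

\begin{proof}
The elements $c,x,\tau_p$ are dual to the basis $-1,2,p$ of $H^1(G,\F_2)$. So the presentation is minimal and $\mathcal R/\mathcal R^2[\mathcal R,\Phi]$ is dual to $H^2(G,\F_2)$. The latter is the group of Brauer classes of $\Q$ killed by $2$ and unramified outside $\Sigma\cup\{2,\infty\}$. Evaluation at $r_v$ is the local invariant at $v$, and the only relation among the invariants is that their sum is zero.
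\end{proof}

A \emph{cocycle} for a character $\varphi$ of $\Phi$ is a continuous function with $z(gh)=z(g)+\varphi(g)z(h)$. Its values on the free generators $h$ are arbitrary, and $z(g)=\sum_h\varphi(\partial g/\partial h)z(h)$, where $\partial g/\partial h\in\Z_2[[\Phi]]$ is the Fox derivative.

Let $\Lambda=\Z_2[[T]]$, $\gamma=1+T$ and $\mathfrak m=(2,T)$. Define $\varphi_f:\Phi\to\Lambda^\times$ by sending $x$ to $\gamma$, sending $c$ and the $\tau_p$ with $p\in P$ to $-1$, and sending the other $\tau_p$ to $1$. It is trivial on $\mathcal R$.

\begin{definition}
Write $r_2\equiv\prod_{v\ne2} r_v^{\xi_v}\bmod[\mathcal R,\mathcal R]$ with $\xi_v\in\Z_2[[\Phi]]^\times$, as Proposition \ref{pres} allows. Let $\varpi_p\in\Z_2^\times$ be the value of $\varphi_f(\xi_p)$ at $T=4$ if $f\equiv1\bmod8$, and let $\varpi_p=1$ otherwise. The matrix $M=M(f)$ has rows indexed by $p\in P$, columns indexed by $h\in P\cup\{c,x\}$, and entries
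\[ M_{ph}=\varpi_p\Big(\varphi_f\Big(\frac{\partial\sigma_p}{\partial h}\Big)+\mathbf 1_{h=p}\,\frac{\varphi_f(\sigma_p)-1}2\Big). \]
Here a prime $h$ stands for the generator $\tau_h$.
\end{definition}

If $z$ is a cocycle for $\varphi_f$ with $z(\tau_q)=0$ for all $q\notin P$, then $z(r_q)=0$ for these $q$ and $z(r_\infty)=0$. For $p\in P$ we have
\begin{equation}\label{fox}
\varpi_pz(r_p)=\varpi_p\big(2z(\sigma_p)+(\varphi_f(\sigma_p)-1)z(\tau_p)\big)=2\sum_hM_{ph}z(h).
\end{equation}

\begin{proposition}\label{matrix}
The matrix $M$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item For every $p$ we have $2\sum_{h\ne x}M_{ph}=TM_{px}$.
\item If $f\equiv1\bmod 8$, the sum of the rows vanishes at $T=4$.
\item The entries $M_{pp'}$ $(p'\neq p)$, $M_{pc}$, $M_{px}$ lie in $\Lambda$ and reduce modulo $\mathfrak m$ to $[p,p']$, $a_p$, $b_p$ respectively. Moreover
\[ M_{pp}\in\tfrac12T^{e_p}(1+T\Lambda)+a_p+\textstyle\sum_{p'\ne p}[p,p']+\mathfrak m. \]
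\item If $f$ is exceptional, then $M(t)$ has rank less than $r$ for some $t\in\overline\Q_2$ with $|t|<1$ and $t\ne4$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), apply \eqref{fox} to the coboundary $z=\varphi_f-1$.

At $T=4$ the character $\varphi_f$ is $\theta$ times the character of $\Q(\sqrt f)$. If $f\equiv1\bmod8$, it equals $\theta$ locally at $2$. By Kummer theory $H^1(\Q_2,\Z_2(1))\to H^1(\Q_2,\F_2)$ is surjective. So a local cocycle for $\theta$ can take any values on the three generators, which means that $z(r_2)=0$ for every $z$. Since $z(r_2)=\sum_{p\in P}\varpi_pz(r_p)$, we get (b).

Modulo $\mathfrak m$, a Fox derivative is the exponent of the generator modulo $2$. These exponents are read off from the action of $\sigma_p$ on $\sqrt{p'}$, $\sqrt{-1}$ and $\sqrt2$. Also $\varphi_f(\sigma_p)=\pm\gamma^\alpha$, where $5^{2\alpha}=p^2$ and the sign is $(-1)^{a_p+\sum_{p'}[p,p']}$. As $\alpha\in e_p\Z_2^\times$, this gives (c).

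Suppose that $\lambda>0$, and let $\mathcal X$ be the Galois group of the maximal unramified abelian pro-$2$ extension of $F_\infty$. The layers of the $\Z_2$-extension of $\Q$ have odd class number, so the involution in $\gal(F_\infty|\Q)$ acts on $\mathcal X$ as $-1$. There is a nonzero homomorphism $\mathcal X\to\overline\Q_2(\psi)$ that is equivariant for some character $\psi$ of $\gal(F_\infty|\Q)$, and $\psi$ is $-1$ on the involution. By inflation and restriction it comes from a nonzero class in $H^1(\psi)$. Here we use the cohomology of the maximal extension of $\Q$ unramified outside $2f\infty$.

Leopoldt's conjecture for abelian fields \cite{Bru67} shows that $\psi$ has infinite order. Hence $\psi$ is nontrivial locally at $2$. There the class comes from an abelian extension of $\Q_2$, so it is locally trivial. At $p\in P$ the local $H^1$ vanishes, because $\psi(\tau_p)=-1$. By Poitou--Tate duality $H^2(\varphi)\ne0$ for $\varphi=\theta\psi^{-1}$. Since $\varphi$ is odd, Tate's Euler characteristic formula gives $\dim H^1(\varphi)\ge2$, so the cocycles form a space of dimension at least $3$. They factor through $G$, and $\varphi$ is $\varphi_f$ evaluated at $t=5\psi(x)^{-1}-1\ne4$. Now \eqref{fox} gives (d).
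\end{proof}

We also record how the entries depend on $f$. Map $\Z_2[[\Phi]]$ to $\Lambda[Y_p:p\in\Sigma]/(Y_p^2+2Y_p)$ by $x\mapsto\gamma$, $c\mapsto-1$, $\tau_p\mapsto1+Y_p$. Let $\xi_I\in\Lambda$ be the coefficient of $\prod_{p\in I}Y_p$ in the image of $\xi$. It does not depend on $f$, and
\begin{equation}\label{expand}
\varphi_f(\xi)=\sum_{I\subset P}(-2)^{\#I}\xi_I .
\end{equation}

\section{Perturbations of the matrix}\label{S2}

Fix integers $k\ge4$ and $K\ge(k+5)\max_{p\in P}e_p$. Fix also a subset $P_0\subset P$, which will later be the set of small prime factors, and put
\[ V=\{p\in P\smallsetminus P_0:e_p\le4\},\qquad V_4=\{p\in V:e_p=4\}. \]
We denote by $\Omega$ a complete algebraically closed valued extension of $\Q_2$, by $O$ its valuation ring, and reduction to the residue field by a bar. Vectors and matrices carry the maximum norm.

Let $\mathcal M$ be the $\Q_2$-vector space of matrices of the same shape as $M$ that satisfy (a) and (b) of Proposition \ref{matrix}, and whose entries are polynomials of degree at most $K$, or at most $K-1$ in column $x$. Replace each entry of $M$ by its remainder on division by $T^K(T-4)$, or by $T^{K-1}(T-4)$ in column $x$. The result $M^\flat$ lies in $\mathcal M$ and still satisfies (c).

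For $A\in\mathcal M\otimes\Omega$, let $W(A)$ be the $r\times(r+1)$ matrix obtained as follows. Delete column $c$. If $f\equiv1\bmod8$, also replace one fixed row $p_0$ by the row $A_*=2\sum_pA_p/(T-4)$. We call $A$ \emph{degenerate} if $W(A)(t)$ has rank less than $r$ for some $t\in\Omega$ with $|t|<1$.

\begin{definition}
Define ideals of $\Lambda$ by
\[ I_{ph}=\begin{cases}(2,T^{\min(e_p,e_h)}),&\text{if }p,h\in V,\\ (2),&\text{if exactly one of $p,h$ lies in }V,\\ (4,2T^{e_p}),&\text{if }p=h\notin V,\\ (4),&\text{otherwise.}\end{cases} \]
Let $L_0$ be the lattice of $A\in\mathcal M$ with $A_{ph}\in I_{ph}$ for all $p,h$. Let $\kappa_{pp'}$ be the linear form $y\mapsto y_p-y_{p'}$. Viewing matrices as bilinear forms, a \emph{move} is one of the matrices
\[ \kappa_{pp'}\otimes\kappa_{qq'}+\kappa_{qq'}\otimes\kappa_{pp'},\qquad \gamma\,\kappa_{pp'}\otimes\kappa_{qq'}+\gamma^3\,\kappa_{qq'}\otimes\kappa_{pp'}, \]
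with $p,p',q,q'\in V$ distinct. Let $L\subset\mathcal M$ be generated by $L_0$ and the moves. Then $2L\subset L_0$, and we choose moves $E_1,\dots,E_N$ that form a basis of $L/L_0$.
\end{definition}

The moves are the directions in which we shall prove equidistribution. We have no control in the directions of $L_0$.

\begin{lemma}\label{approx}
If $f$ is exceptional, then $M^\flat+2^kL\otimes O$ contains a degenerate matrix.
\end{lemma}

\begin{proof}
Take $t$ as in Proposition \ref{matrix}(d). Then $|t|^{e_p}\le|2|$ for some $p$, since otherwise the diagonal of $M(t)$ dominates and the rank is $r$. Hence $|t|^{K-1}\le|2^{k+4}|$. Write $M-M^\flat=(T-4)T^{K-1}Q$, where $Q$ has entries in $\frac12\Lambda$. Let $H\in\mathcal M\otimes\Omega$ agree with $(T-4)t^{K-1}Q(t)$ outside column $c$, that column being determined by relation (a). Then $H\in2^kL\otimes O$, and $M^\flat+H$ takes the value $M(t)$ at $t$.
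\end{proof}

The \emph{class} of an odd prime $p$ is the pair $(a_p,\min(e_p,16))$, which depends only on $p\bmod64$. There are ten classes. For each value of $a_p$, their densities among the primes are $\frac14,\frac18,\frac1{16},\frac1{32},\frac1{32}$. A function on a set of primes is \emph{simple} if it depends only on the class. For a function $y$ on $P$ with values in a field of characteristic $2$, put
\[ (\Delta y)_p=\sum_{p'\ne p}[p,p'](y_p+y_{p'}). \]

\begin{definition}\label{generic}
We call $f$ \emph{generic} if each class contains at least three primes of $P\smallsetminus P_0$ and the following holds. Let $Q_0,Q_1$ be unions of classes such that the density of $Q_1$ exceeds that of $Q_0$ by at least $\frac1{16}$. Let $Z$ consist of $P_0$ and at most two more primes. Suppose that $y:P\to\F_2$ is simple outside $Q_0\cup Z$, and that $\Delta y$ or $\Delta y+(a_py_p)_p$ is simple on $(P\cap Q_1)\smallsetminus Z$. Then $y$ is constant.
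\end{definition}

The conditions on $y$ are linear over $\F_2$, so the same conclusion holds over every field of characteristic $2$. Until the end of Section \ref{S3} we assume that $f$ is generic.

Let $t\in\Omega$ with $|t|<1$. If $|t|\le|2|$, put $W_t(A)=W(A)(t)$. If $|t|>|2|$, let $W_t(A)$ be $A(t)$ without column $x$. By relation (a), in both cases $W_t(A)$ has the same rank as $W(A)(t)$. A \emph{right solution} is a vector $y$ over $O$ with $\|W_t(M^\flat)y\|<1$. A \emph{left solution} $u$ is defined in the same way. Coordinates that are absent, among $y_c,y_x,u_{p_0},u_*$, are taken to be zero.

Put $\alpha_p=\max(|2|,|t|^{e_p})$ and $\alpha=\max(|2|,|t|^4)$. By Proposition \ref{matrix}(c), a left or right solution $y$ satisfies
\begin{equation}\label{size}
|y_p|\le|2|/\alpha_p\qquad(p\in P).
\end{equation}
Let $\omega_p(y)$ be the reduction of $t^{e_p}y_p/2$. For every $p\in P$, row $p$ and column $p$ give
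\begin{align}
(\Delta\bar y)_p+a_p(\bar y_p+\bar y_c)+b_p\bar y_x+\omega_p(y)&=0,\label{row}\\
(\Delta\bar u)_p+a_p\textstyle\sum_{p'}a_{p'}\bar u_{p'}+b_p\bar u_*+\omega_p(u)&=0.\label{col}
\end{align}
The second equation uses quadratic reciprocity and the congruence $M^\flat_{*p}\equiv b_p\bmod\mathfrak m$. The first one also holds for $p_0$ when that row has been replaced, because the row is then an integral combination of the others.

\begin{lemma}\label{solutions}
Let $Z\subset V$ have at most two elements.
\begin{enumerate}[label=(\alph*)]
\item Let $|t|^2>|2|$ and let $y$ be a left or right solution of norm $1$. Then $|y_p-y_{p'}|\ge|2|/\alpha$ for some $p,p'\in V_4\smallsetminus Z$.
\item Let $|t|^2\le|2|$. Let $u$ be a left solution and $y$ a right solution. If $\bar u+\bar y$ is constant on $V\smallsetminus Z$, then $\bar u=0$ and $\bar y=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
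(a) Suppose not. Then $\bar y_p$ and $\omega_p(y)$ are constant on $V_4\smallsetminus Z$, and $\bar y_p=0$ for $e_p\le2$ by \eqref{size}. If $|t|^8>|2|$, then $\bar y_p=0$ for $e_p\le8$, and we take $Q_0=\{e_p\ge16\}$ and $Q_1=\{e_p=4\}$. Otherwise $\omega_p(y)=0$ for $e_p\ge16$, and we take $Q_0=\{e_p\ge8\}$ and $Q_1=\{e_p=4\text{ or }e_p\ge16\}$. By \eqref{row} or \eqref{col} and genericity, $\bar y$ is constant on $P$, hence zero on $P$. For a right solution, \eqref{row} now says that $a_p\bar y_c$ is constant on $V_4\smallsetminus Z$, so $\bar y_c=0$. This contradicts $\|y\|=1$.

(b) Add \eqref{row} and \eqref{col}. This shows that $\Delta(\bar u+\bar y)$ is simple on the primes of $V\smallsetminus Z$ that lie in $Q_1=\{a_p=0,\ e_p\in\{2,4\}\}$. Taking $Q_0=\{e_p\ge8\}$, we find that $\bar u+\bar y$ is constant on $P$. The same sum then shows that $\bar y$ is simple on the primes with $a_p=1$ and $|t|^{e_p}\le|2|$. On the primes with $|t|^{e_p}>|2|$ it vanishes. We now apply \eqref{row} and genericity with
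\begin{align*}
Q_0&=\{a_p=0\},& Q_1&=\{a_p=1\text{ or }e_p\ge2\}&&\text{if }|t|\le|2|,\\
Q_0&=\{a_p=0,\ e_p\ge2\},& Q_1&=\{e_p\ge4\}\cup\{a_p=1,\ e_p=2\}&&\text{if }|t|>|2|.
\end{align*}
It follows that $\bar y$, and hence $\bar u$, is constant on $P$.

If $|t|>|2|$, both constants are zero by \eqref{size}, and \eqref{row} at a prime with $a_p=1$, $e_p=4$ gives $\bar y_c=0$.

Let $|t|\le|2|$. The same equation shows that $\bar y$ vanishes on $P$, and then a prime with $e_p=1$ gives $\bar y_x=0$. If $f\equiv1\bmod8$, then $\bar u$ vanishes on $P$ because $u_{p_0}=0$, and \eqref{col} gives $\bar u_*=0$. If $f\not\equiv1\bmod8$ and $\bar u\ne0$, then \eqref{col} gives $\sum a_p=0$ and column $x$ gives $\sum b_p=0$. These two equalities say that $f\equiv1\bmod8$, a contradiction.
\end{proof}

The next proposition says that no perturbation in $L_0$ can compensate for a generic combination of moves.

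\begin{proposition}\label{trans}
Let $j\ge4$, $s\in O^N$ and $H\in L_0\otimes O$. If $M^\flat+2^j(\sum s_iE_i+H)$ is degenerate, then $\bar s_1,\dots,\bar s_N$ are algebraically dependent over $\F_2$.
\end{proposition}

\begin{proof}
Let $t$ be a point at which the rank drops, and let $O_1$ be the valuation ring of $\Q_2(t)$. We apply $W_t$ to all matrices and then rescale them.

If $|t|^2\le|2|$, we do not rescale, and we put $\beta=1$ and $\beta'=\max(|2|,|t|)$. If $|t|^2>|2|$, we put $\beta=|t|^2$ and $\beta'=\alpha$. We then multiply row $p$ and column $p$ by an element of $\Q_2(t)$ of absolute value $\alpha/\alpha_p$, equal to $1$ for $p\in V_4$. We multiply column $c$ by an element of absolute value $\alpha/|2|$. All these factors have absolute value between $|2|$ and $|2|^{-1}$. By the definition of the $I_{ph}$, in both cases the moves now have norm at most $1$ and the elements of $L_0\otimes O$ have norm at most $\beta'<\beta$.

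Let $W_0$ be the matrix obtained from $M^\flat$. Choose bases $u^{(1)},\dots,u^{(r)}$ of $O_1^r$ and $y^{(1)},\dots,y^{(r+1)}$ of $O_1^{r+1}$ in which $W_0$ is diagonal. Let $\mathcal U$ be spanned by those $u^{(i)}$ whose diagonal entry has absolute value at most $|2^j|/\beta$, and let $m$ be its rank. Let $\mathcal Y$ be spanned by the corresponding $y^{(i)}$ and by $y^{(r+1)}$. On the remaining basis vectors the perturbed matrix is invertible, and the inverse has norm less than $\beta/|2^j|$. Taking the Schur complement, we find that $m\ge1$ and that an $m\times(m+1)$ matrix of the form
\begin{equation}\label{schur}
\Big(2^{-j}W_0+\sum s_iE_i\Big)\Big|_{\mathcal U\times\mathcal Y}+H',\qquad\|H'\|<\beta,
\end{equation}
has rank less than $m$.

We claim that the $O_1$-span of the moves, restricted to $\mathcal U\times\mathcal Y$, contains every bilinear form of norm at most $\beta$. Take a nonzero vector of $\mathcal U$ or $\mathcal Y$, undo the rescaling, and normalize it to have norm $1$. The result is a solution, because $|2^{j-2}|/\beta<1$.

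Suppose that $|t|^2>|2|$. By \eqref{size} and Lemma \ref{solutions}(a), the rescaled norm of any vector of $\mathcal U$ or $\mathcal Y$ is the largest absolute value of a form $\kappa_{pp'}$ on it, with $p,p'\in V_4\smallsetminus Z$. So these forms generate the dual modules $\mathcal U^*$ and $\mathcal Y^*$, for every $Z$. Taking $Z=\{q,q'\}$, we see that the tensors $\kappa_{pp'}\otimes\kappa_{qq'}$ with distinct indices generate $\mathcal U^*\otimes\mathcal Y^*$. The span of the moves contains $\gamma-\gamma^3$ times each of these tensors, and $|\gamma-\gamma^3|=|t|^2$ at $T=t$.

Suppose that $|t|^2\le|2|$. By Lemma \ref{solutions}(b), the $\kappa_{pp'}$ with $p,p'\in V\smallsetminus Z$ generate $(\mathcal U\oplus\mathcal Y)^*$. As before, the span of the moves contains $\kappa\otimes\kappa'+\kappa'\otimes\kappa$ for all $\kappa,\kappa'$ in this dual. Choosing $\kappa$ zero on $\mathcal Y$ and $\kappa'$ zero on $\mathcal U$ proves the claim.

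Every move is a combination of the $E_i$ modulo $L_0$, and $\beta'<\beta$. By Nakayama's lemma the claim also holds for the span of the $E_i$. We can therefore absorb $H'$ in \eqref{schur}: there is $s'\in O^N$ with $\bar s'=\bar s$ such that $(2^{-j}W_0+\sum s_i'E_i)|_{\mathcal U\times\mathcal Y}$ has rank less than $m$. This expression is a surjective affine function of $s'$, defined over $\Q_2(t)$. The matrices of rank less than $m$ have codimension $2$. Hence the transcendence degree of $\Q_2(t,s')$ over $\Q_2$ is at most $1+(N-2)<N$. So the $s_i'$ satisfy a nontrivial polynomial relation over $\Q_2$, which we make primitive and reduce.
\end{proof}

\section{The local degree of the degenerate locus}\label{S3}

Complete $E_1,\dots,E_N$ to a basis of $L$ with elements of $L_0$. This gives coordinates $(s,h)$ on the polydisc $\mathcal B_j=M^\flat+2^jL\otimes O$. Analytic functions on $\mathcal B_j$ are elements of the Tate algebra $\Q_2\langle s,h\rangle$, which is factorial and satisfies the Nullstellensatz \cite{BGR84}. The \emph{reduction} of a nonzero analytic function is the polynomial in $\F_2[s,h]$ obtained after scaling it to norm $1$.

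\begin{lemma}\label{function}
There is a nonzero squarefree analytic function $R$ on $\mathcal B_4$, unique up to a unit, whose zeros over every $\Omega$ are the degenerate matrices. Its reduction has degree at most $2r^2K$.
\end{lemma}

\begin{proof}
Let $\mathcal O=\Z_2\langle s,h\rangle$ and let $A$ be the universal matrix on $\mathcal B_4$. Multiply by $2$ all rows of $W(A)$ other than $A_*$. We get a matrix $(A'\,|\,v)$ over $\mathcal O[[T]]$, where $v$ is column $x$. By Proposition \ref{matrix}(c), $A'$ modulo $2$ is a matrix over $\F_2[[T]]$ with nonzero determinant. By $2$-adic completeness the cokernel of $A'$ is free over $\mathcal O$ of some finite rank $n$, compatibly with specialization. The eigenvalues of $T$ on it lie in the open unit disc. A point of $\mathcal B_4$ is degenerate exactly when $v$ fails to generate this cokernel over $\Omega[T]$. That happens exactly when $\det(v,Tv,\dots,T^{n-1}v)$ vanishes. This determinant is not identically zero, by Proposition \ref{trans}. Let $R$ be the product of its distinct irreducible factors.

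For each $t$ the linear map $A\mapsto W(A)(t)$ is surjective onto the $r\times(r+1)$ matrices. So two distinct maximal minors of $W(A)(T)$ have no common factor as polynomials in $A$ and $T$. Their resultant in $T$ is a nonzero polynomial on $\mathcal M$ of degree at most $2r^2K$, and it vanishes on the degenerate matrices. Hence $R$ divides it. Reduction is multiplicative, so the bound follows.
\end{proof}

\begin{definition}
For $j\ge4$, let $\overline R_j$ be the reduction of the restriction of $R$ to $\mathcal B_j$, and let $D_j$ be its degree. The number $D_j$ depends only on the coset $M^\flat+2^jL$.
\end{definition}

\begin{proposition}\label{halving}
Let $j\ge4$. For $A\in M^\flat+2^jL$, let $m_j(A)$ be the multiplicity of $\overline R_j$ at the reduction of the point $A$.
\begin{enumerate}[label=(\alph*)]
\item We have $D_{j+1}\le m_j(M^\flat)\le D_j\le 2r^2K$.
\item The number $m_j(A)$ depends only on $A$ modulo $2^jL_0$. Its average over $M^\flat+2^jL$ is at most $D_j/2$.
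\item If $f$ is exceptional, then $D_k\ge1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Scale $R$ to norm $1$ on $\mathcal B_j$ and expand it about $M^\flat$. Some monomial of degree $m_j(M^\flat)$ has a unit coefficient. After all variables are multiplied by $2$, this monomial strictly dominates all those of higher degree. This proves (a).

Suppose that $\overline R_j$ involves the variables $h$. Choose $\Omega$ and $s\in O^N$ with algebraically independent reductions. Then $R(s,\cdot)$ has nonconstant reduction, so it has a zero, contrary to Proposition \ref{trans}. Thus $\overline R_j\in\F_2[s]$. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS13}, the multiplicities of a nonzero polynomial of degree $D$ at the points of $\F_2^N$ add up to at most $2^{N-1}D$. This proves (b).

Finally, a function with constant reduction has no zeros, so (c) follows from Lemma \ref{approx}.
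\end{proof}

\section{Equidistribution of the digits}\label{S4}

Let $\ell=\log\log X$ and $r_0\le r\le2\ell$, where $r_0$ is a large absolute constant. All implied constants are absolute. Put
\[ \varepsilon=10^{-4},\quad k=\lfloor\varepsilon r/10\rfloor,\quad K=(k+5)\lceil2^{k/2}\rceil,\quad X_0=(\log X)^{1000}\exp(e^{\varepsilon r}). \]
Let $\Sigma$ be the set of odd primes up to $3X$. A prime is \emph{small} if it is at most $X_0$ and \emph{large} otherwise. We let $P_0$ be the set of small prime factors of $f$.

\begin{definition}
A \emph{box} is a set $\mathcal P_1\times\dots\times\mathcal P_r$ of tuples of odd primes with product at most $3X$, of the following form. The first factors are singletons, consisting of distinct small primes in increasing order. Each other factor is the set of primes that lie in one odd residue class modulo $64$ and in one interval $(X_0(1+\frac1r)^m,X_0(1+\frac1r)^{m+1}]$, with $m\in\Z_{\ge0}$. The box is \emph{balanced} if at most $10\varepsilon r$ positions are small, and the number of positions in each of the ten classes differs from $r$ times its density by at most $\varepsilon r$.
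\end{definition}

We identify a tuple of distinct primes with its product $f$, and we index rows and columns by positions. We write $\Av$ for a uniform average. In averages over a box, tuples with a repeated prime contribute zero.

The zero-free half-plane \cite[Theorem 1.1]{CT26} and the effective Chebotarev theorem \cite[Theorem 1.1]{FSW26} imply the following. For every finite Galois extension $F'|\Q$, every conjugacy class $C$ and every $y\ge2$,
\begin{equation}\label{cheb}
\#\{p\le y:\mathrm{Frob}_p\in C\}=\frac{\#C}{[F':\Q]}\operatorname{Li}(y)+O\big(y^{63/64}\log(|d_{F'}|\,y^{[F':\Q]})\big).
\end{equation}

\begin{lemma}\label{cancel}
A large factor $\mathcal P_i$ of a box has at least $X_0^{1/2}$ elements. Let $F'\supset\Q(\zeta_{64})$ be Galois over $\Q$ of degree at most $\exp(r^34^k)$, with at most $5r$ ramified primes, all at most $3X$. Let $\Theta$ be a class function on $\gal(F'|\Q)$ with $|\Theta|\le1$, whose sum over each fibre of the map to $\gal(\Q(\zeta_{64})|\Q)$ is zero. Then $\Av_{q\in\mathcal P_i}\Theta(\mathrm{Frob}_q)\ll X_0^{-1/100}$.
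\end{lemma}

\begin{proof}
If $\mathcal P_i$ lies near $y$, then \eqref{cheb} gives $\#\mathcal P_i\gg y/(r\log y)$. The standard bound for the different gives $\log|d_{F'}|\ll[F':\Q]^2r\log X$. The main terms in \eqref{cheb} cancel, so the average is $\ll[F':\Q]^3r^2(\log X)^2X_0^{-1/64}$.
\end{proof}

\begin{proposition}\label{mostgeneric}
In a balanced box, the proportion of $f$ that are not generic is $O(2^{-r/20})$.
\end{proposition}

\begin{proof}
Consider the symbols $[p_i,p_{i'}]$ with $i<i'$ and at least one of the two positions large. A nonempty sum of them is, as a function of some large $p_i$, a nontrivial quadratic character plus a constant. By Lemma \ref{cancel} their joint law is uniform up to $O(2^{r^2}X_0^{-1/100})=O(2^{-r})$ in total variation. So we may assume that it is uniform.

Each class contains enough large primes. There are $O(r^2)$ choices of $Q_0,Q_1,Z$ in Definition \ref{generic}. For each of them there are $O(2^{\#(P\cap Q_0)+\#P_0})$ choices of $y$. If $y$ is nonconstant, pick $p',p''$ with $y_{p'}\ne y_{p''}$. For every other large $p$, exactly one of $[p,p']$ and $[p,p'']$ occurs in $(\Delta y)_p$, and these symbols are independent. So $\Delta y$ is uniformly distributed on such $p$. It satisfies the condition on $Q_1$ with probability $O(2^{-\#(P\cap Q_1)+\#P_0})$. The total is $O(r^22^{-r/16+30\varepsilon r})$.
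\end{proof}

We turn to the higher digits. Let $S=\{0,1,\dots,n\}$, with $n\ge3$, label a set of positions in $V$, in such a way that $e_0\ge e_i$ for all $i$. For a tuple $(p_i)_{i\in S}$ of distinct primes, consider the coefficients
\[ (\partial\sigma_{p_m}/\partial\tau_{p_{m'}})_{\{p_i:i\in I\}},\qquad(\partial g_l/\partial\tau_{p_{m'}})_{\{p_i:i\in I\}}\qquad\bmod(2,T^4), \]
where $l\in\{1,2,3\}$ and the positions that occur are distinct. Those that do not involve all positions of $S$ are the \emph{lower symbols}. The coefficients of the first kind with $I=S\smallsetminus\{m,m'\}$ define the \emph{top symbol}
\[ \nu=(\nu_{mm'})\in\mathcal N=\bigoplus_{m\ne m'}\Lambda/(2,T^{\min(e_m,e_{m'})}). \]
A \emph{cube} is a choice of two primes in each position, all distinct. Its $2^{n+1}$ \emph{vertices} are tuples. The following reciprocity law is proved in Appendix \ref{app}.

\begin{theorem}\label{recip}
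Let $d=(p_i,p_i')_{1\le i\le n}$ consist of distinct primes. There are a homomorphism $\rho_d$ from $\Phi$ onto a group of order $\exp(O(n^22^n))$, a normal subgroup $Z_d$ of that group, and a homomorphism $\nu_d:Z_d\to\mathcal N$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item These data do not depend on the marking, and $\rho_d(\tau_q)=1$ for $q$ not in $d$. Conjugation by $g\in\Phi$ on $Z_d$ depends only on the exponent of $x$ in $g$ modulo $4$.
\item Suppose that $q,q'$ complete $d$ to a cube, and that every lower symbol is constant on its vertices. Then $\rho_d$ factors through $G$, it maps $\sigma_q$ and $\sigma_{q'}$ into $Z_d$, and
\[ \sum_{\mathrm{vertices}}\nu=\nu_d(\rho_d(\sigma_q))+\nu_d(\rho_d(\sigma_{q'})). \]
\item Let $l,i,i'\ne0$ be distinct positions and let $s\in\Z$. There is a commutator $\zeta\in\Phi$, which becomes trivial if any one of $\tau_{p_1},\dots,\tau_{p_n}$ is set to $1$, such that $\rho_d(\zeta)\in Z_d$ and
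\[ \nu_d(\rho_d(\zeta))=\gamma^s\kappa_{0l}\otimes\kappa_{ii'}+\gamma^{-s}\kappa_{ii'}\otimes\kappa_{0l}. \]
\end{enumerate}
\end{theorem}

We use a random marking. Starting from a fixed one, we conjugate $(\sigma_p,\tau_p)$ by $x^{i_p}$, where the $i_p\in\{0,1,2,3\}$ are independent and uniform. For each outcome the lifts to $\Phi$ and the $\xi_v$ are chosen once, independently of $f$.

Fix a balanced box, and fix the primes in the positions outside $V$, subject to $e_p\le2^{k/2}$. Then $\mathcal M$, $L_0$ and $L$ are fixed. For $4\le j<k$, let $\mathcal G_j$ be the group of all matrices with entries in $\frac12\Z_2[T]$ of degree at most $K$, the entry $(p,h)$ being taken modulo $2^jI_{ph}$. Its order is $\exp(O(r^3K))$. The class of $M^\flat$ in $\mathcal G_j$ determines $M^\flat$ modulo $2^jL_0$.

\begin{proposition}\label{equi}
Let $\vartheta$ be a character of $\mathcal G_j$ that is nontrivial on $2^jL$. Then the average of $|\Av_f\,\vartheta(M^\flat(f))|$ over the markings is at most $\exp(-e^{\varepsilon r/2})$.
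\end{proposition}

\begin{proof}
We have $\vartheta(2^jE)=-1$ for some move $E$. Choose a set $S\subset V$ of $n+1=j+2$ positions that contains the four positions of $E$, and label it as above. Fix the primes outside $S$. Define a character of $\mathcal N$ by $\eta(\nu)=\vartheta(2^j\nu)$. Since $\kappa_{ll'}=\kappa_{0l'}-\kappa_{0l}$, the character $\eta$ takes the value $-1$ on one of the elements in Theorem \ref{recip}(c).

Expand the Fox derivatives and the $\varpi_p$ by \eqref{expand}. To know the class of $M^\flat$ we need the values $\varphi_f(\sigma_p)$. We also need the terms with $\#I\le j$ when the row or the column lies in $V$, and the terms with $\#I\le j+1$ otherwise. On the diagonal this uses $\varphi_f(\sigma_p)-1\in(2,T^{e_p})$. The value $\varphi_f(\sigma_p)$ is determined by $p$ and by Legendre symbols. Each of the listed terms omits a position of $S$, except for the terms that define the top symbol. Hence
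\[ \vartheta(M^\flat)=\Xi(J_0,\dots,J_n)\,\eta(\nu), \]
where $|\Xi|\le1$, and $J_i$ does not depend on $p_i$ and takes $\exp(O(r^3K))$ values. Namely, $J_i$ records for each entry and each $\varpi_p$ the sum of the terms whose first omitted position is $i$, and it records those data for the $\varphi_f(\sigma_p)$ that do not involve $p_i$. These are truncated like $M^\flat$ and reduced modulo $2^{j+3}$.

We add to $J_i$ the lower symbols that omit $i$, and the list of coincidences among the primes other than $p_i$. The values of $(J_0,\dots,J_n)$ cut the box into $\exp(O(r^52^k))$ cells. The indicator $C$ of a cell is a product $\prod_iC_i$, where $C_i$ is an indicator independent of $p_i$. Since $n\le k$, it suffices to show that for each cell the average of $|\Av\,C\eta(\nu)|$ over the markings is $O(X_0^{-4^{-n-1}/100})$.

We use the box norm inequality (see \cite{Gow07}), which follows from $n+1$ applications of Cauchy--Schwarz. If $g$ is a real function of $n+1$ variables, and $|h_i|\le1$ with $h_i$ independent of the $i$-th variable, then
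\[ \Big|\Av\,g\prod_ih_i\Big|^{2^{n+1}}\le\Av_{z^0,z^1}\prod_{\epsilon\in\{0,1\}^{n+1}}g(z_0^{\epsilon_0},\dots,z_n^{\epsilon_n}). \]

Put $\Psi_d(g)=\eta(\nu_d(\rho_d(g)))$ if $d$ has distinct entries, $\rho_d$ factors through $G$ and $\rho_d(g)\in Z_d$. Put $\Psi_d(g)=0$ otherwise. Apply the inequality to $C\eta(\nu)$. Repeated primes have probability $O(r^2X_0^{-1/2})$, so Theorem \ref{recip}(b) gives
\[ |\Av\,C\eta(\nu)|^{2^{n+1}}\le\Av_{d,q,q'}\Big(\Psi_d(\sigma_q)\Psi_d(\sigma_{q'})\prod_{\mathrm{vertices}}C\Big)+O(r^2X_0^{-1/2}). \]
Fix $q'$, and regard $q$ and the pairs $d_i=(p_i,p_i')$ as the variables. The expression is $\Psi_d(\sigma_q)$ times bounded factors, each of which omits one variable. A second application of the inequality bounds the average by
\begin{equation}\label{second}
\Big(\Av_{d^0,d^1}\big|\Av_q\,\Theta(\sigma_q)\big|^2\Big)^{2^{-n-1}},\qquad\text{where }\Theta=\prod_{\epsilon\in\{0,1\}^n}\Psi_{d^\epsilon}.
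\end{equation}

We may assume that the $4n$ primes of $d^0,d^1$ are distinct, and we fix $i_p$ for these primes. By Theorem \ref{recip}(a), the remaining $i_q$ affect neither whether the $\rho_{d^\epsilon}$ factor through $G$, nor the resulting homomorphisms on $G$. If one of them does not factor, then $\Theta=0$. Otherwise $\Theta$ is a function on $\gal(F'|\Q)$, for a field $F'$ as in Lemma \ref{cancel}.

Take $\zeta$ from Theorem \ref{recip}(c) for $d^0$, with $\Psi_{d^0}(\zeta)=-1$. It is killed by all the other $\rho_{d^\epsilon}$, and it acts trivially on $\Q(\zeta_{64})$. So $\Theta(g\zeta)=-\Theta(g)$, and $\Theta$ has sum zero on each fibre over $\gal(\Q(\zeta_{64})|\Q)$. The same holds for $\Theta'(g)=\frac14\sum_{i=0}^3\Theta(x^igx^{-i})$, which is a class function by Theorem \ref{recip}(a). For $q$ outside $d^0,d^1$, the random variables $\Theta(\sigma_q)$ are independent with mean $\Theta'(\mathrm{Frob}_q)$. By Lemma \ref{cancel}, the average of $|\Av_q\Theta(\sigma_q)|^2$ over the markings is $O(X_0^{-1/50})$. Inserting this in \eqref{second} and using Jensen's inequality gives the required bound.
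\end{proof}

\begin{corollary}\label{inbox}
In a balanced box, the proportion of $f$ that are exceptional and satisfy $\max_{p\mid f}e_p\le2^{k/2}$ is $O(r^32^{-k/2})$.
\end{corollary}

\begin{proof}
By Proposition \ref{mostgeneric} it suffices to count generic $f$. Genericity can be read off from the coset $M^\flat+2^4L$. We set $D_j=m_j=0$ on cosets that do not come from a generic $f$.

Fix the primes outside $V$. Compare the law of $M^\flat$ in $\mathcal G_j$ with its average under translation by $2^jL$. By Fourier inversion their $\ell^1$-distance is at most $\sum_\vartheta|\Av\,\vartheta(M^\flat)|$, summed over the characters of Proposition \ref{equi}. Averaging over both $f$ and the marking, Proposition \ref{halving} gives
\[ \Av\,D_{j+1}\le\Av\,m_j(M^\flat)\le\tfrac12\Av\,D_j+2r^2K\,\#\mathcal G_j\exp(-e^{\varepsilon r/2}) \]
for $4\le j<k$. The last term is $O(2^{-r})$. Hence $\Av\,D_k\ll r^2K2^{-k}$, and Proposition \ref{halving}(c) completes the proof.
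\end{proof}

\section{Proof of the main theorems}\label{S5}

Put $N_r=X\ell^{r-1}/((r-1)!\log X)$. For $1\le r\le2\ell$ we have $N_r\ge X/\log X$. By the Sathe--Selberg theorem \cite[Chapter II.6]{Ten15}, for large $X$ the number of odd squarefree $f\le X$ with $r$ prime factors is $\asymp N_r$ in this range. Sums over $f$ below are restricted to such $f$.

Let $g$ be multiplicative with $0\le g(p)\le2$. For $f>\sqrt X$, use $\frac12\log X\le\sum_{p\mid f}\log p$ and Chebyshev's bound. This gives
\begin{equation}\label{mult}
\sum_{f\le X}g(f)\ll\frac X{(r-1)!\log X}\Big(\sum_{p\le X}\frac{g(p)}p\Big)^{r-1}+2^r\sqrt X.
\end{equation}

\begin{proof}[Proof of Theorem B]
By enlarging $C_0$ we may assume that $r\ge r_0$. Every $f\le X$ lies in a box, since $(1+\frac1r)^r<3$.

We first count the $f$ in unbalanced boxes. In \eqref{mult} take $g(p)=e^{\pm4\varepsilon}$ on one class and $g(p)=1$ elsewhere. As in Hoeffding's inequality, this shows that the condition on that class fails for $O(e^{-2\varepsilon^2r}N_r)$ values of $f$. Next take $g(p)=2$ on the small primes and $g(p)=1$ elsewhere. Since $\sum_{p\le X_0}1/p\le3\varepsilon\ell$, the number of $f$ with more than $10\varepsilon r$ small prime factors is $O(2^{-10\varepsilon r}e^{3\varepsilon r}N_r)$.

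Next we count the $f$ that have a prime factor $p$ with $e_p>2^{k/2}$. Such primes are congruent to $\pm1$ modulo a fixed power of $2$ of size $\asymp2^{k/2}$. By the Brun--Titchmarsh inequality, the sum of their reciprocals up to $X$ is $O(2^{-k/2}\ell)$. For $p\le\sqrt X$ we count the cofactors $f/p$ by \eqref{mult}. For $p>\sqrt X$ we fix the cofactor and count $p$ by Brun--Titchmarsh. The total is $O(r2^{-k/2}N_r)$.

Finally we sum Corollary \ref{inbox} over the balanced boxes. An integer with $m$ large prime factors occurs $m!$ times as a tuple of a box, so we give weight $1/m!$ to a box with $m$ large positions. At least half of the tuples in any box have distinct entries. So the weighted total size of the boxes is $O(N_r)$.

Altogether there are $O(e^{-\varepsilon^2r}N_r)$ exceptional $f$, and we may take $c_0=\varepsilon^2$.
\end{proof}

\begin{proof}[Proof of Theorem A]
It suffices to count odd $f$. The divisor function has sum $O(X\log X)$ up to $X$, so at most $O(X(\log X)^{1-2\log2})$ integers have more than $2\ell$ prime factors. By Theorem B, the number of the other exceptional $f$ is
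\[ \ll\sum_{r\ge1}e^{-c_0r}N_r\ll X(\log X)^{e^{-c_0}-1}. \]
So we may take $\delta=1-e^{-c_0}$.
\end{proof}

\section{Further remarks}\label{S6}

The proof allows $\delta=10^{-9}$; we have not optimized the constants. The estimate \eqref{cheb} also follows from the generalized Riemann hypothesis \cite{LO77}, and any fixed exponent less than $1$ in it would suffice after adjusting $X_0$.

Controlling the digit of $2^j$ takes $j+2$ prime factors of $f$. For fixed $r$ the method therefore sees only boundedly many digits, and it cannot show that the exceptional proportion tends to zero with $X$. In particular it gives nothing for prime $f$. A bound $o(X/\log X)$ in Theorem A would imply the conjecture for almost all fields $\Q(\sqrt p)$, and we are not able to prove this.

\appendix
\section{The reciprocity law}\label{app}

We prove Theorem \ref{recip}. For $J\subset S$ and $e\in\{1,2,4\}$, put
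\[ B(J,e)=\F_2[\gamma,\,Y_i:i\in J]/(\gamma^e-1,\,Y_i^2). \]
Let $b\mapsto b^\dagger$ be the involution that inverts $\gamma$ and fixes the $Y_i$. Let $\langle b\rangle$ be the coefficient of $\prod_{i\in J}Y_i$ in $b$. Let $\varphi:\Phi\to B(J,e)^\times$ send $x$ to $\gamma$, send both generators $\tau$ in position $i\in J$ to $1+Y_i$, and send the other generators to $1$. For $m\notin J$, let $z_m$ be the cocycle that is $1$ on both generators in position $m$ and $0$ on the others. Put $w_m=\varphi z_m^\dagger$. For distinct $m,m'\notin J$ there is a unique homomorphism
\[ \rho_{mm'}=\begin{pmatrix}1&w_m&h_{mm'}\\0&\varphi&z_{m'}\\0&0&1\end{pmatrix} \]
on $\Phi$ for which $h_{mm'}$ vanishes on the generators.

\subsection*{Definition of $\rho_d$, and part (a)}
Let $\rho_d$ be the product of the following homomorphisms, with $m,m'\in\{1,\dots,n\}$ distinct:
\begin{enumerate}[label=(\roman*)]
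\item $\left(\begin{smallmatrix}\varphi&z_m\\0&1\end{smallmatrix}\right)$ over $B(S\smallsetminus\{0,m\},e_m)$;
\item $\rho_{mm'}$ over $B(S\smallsetminus\{0,m,m'\},\min(e_m,e_{m'}))$.
\end{enumerate}
Let $Z_d$ consist of the elements of the image for which $\varphi=1$ in every factor, $z_m$ is a multiple of $\prod_{i\in J}Y_i$ in the factors (i), and $w_m=z_{m'}=0$ in the factors (ii). Define $\nu_d$ on $Z_d$ by
\[ (\nu_d)_{0m}=\langle z_m\rangle,\qquad(\nu_d)_{m0}=\langle z_m\rangle^\dagger,\qquad(\nu_d)_{mm'}=\langle h_{mm'}\rangle, \]
using (i) for the first two and (ii) for the last. On $Z_d$, conjugation fixes the factors (ii), and it multiplies $z_m$ in (i) by $\gamma$ raised to the exponent of $x$. Part (a) and the bound on the order follow.

\subsection*{Part (b)}
The coefficient of $\prod_{i\in I}Y_i$ in $z_m(g)$ is the sum of $(\partial g/\partial\tau_{p_m})_{\{p_i:i\in I\}}$ over all choices of primes in the positions $I\cup\{m\}$. The number of choices is even. So the hypothesis on the lower symbols has the following consequence.
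\begin{itemize}
\item[$(*)$] This coefficient vanishes for $g=g_1,g_2,g_3$ if $I\cup\{m\}\ne S$. It vanishes for $g=\sigma_p$ if $p$ is in a position $l\notin I\cup\{m\}$ and $I\cup\{l,m\}\ne S$.
\end{itemize}
The case $I=\emptyset$ shows that the two generators in position $m$ have even total exponent in these elements. In particular, $\varphi(\sigma_p)=1$ if $p$ is in a position $l\notin J$ and $e\le e_l$.

We shall use Proposition \ref{pres} in the following form. Suppose that a homomorphism from $\Phi$ to upper triangular matrices in characteristic $2$, with first and last diagonal entries $1$, sends each $r_v$ with $v\ne2$ to the identity plus an entry in the upper right corner. Then the sum of these entries is the corner entry of $r_2$. That entry is zero if the corner is additive on the subgroup generated by $g_1,g_2,g_3$, because $r_2$ lies in its Frattini subgroup.

In what follows, $c$ and the $\tau_p$ outside the cube map to $1$, so their relators map to $1$. For $p$ in the cube, the image of $\tau_p$ has square $1$, so $r_p$ maps to the commutator of the images of $\sigma_p$ and $\tau_p$. We write $\sum_{p\in m}$ for the sum over the two primes in position $m$.

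\emph{The entries $(0,m)$ and $(m,0)$.} Consider $\rho_{m0}$ over $B(S\smallsetminus\{0,m\},e_m)$. For $p$ in a position $i\ne0,m$, we have $Y_iw_m(\sigma_p)=Y_iz_0(\sigma_p)=0$ by $(*)$, so $r_p$ maps to $1$. For $p$ in position $0$ or $m$ we have $\varphi(\sigma_p)=1$. Then $r_p$ maps to the corner entry $w_m(\sigma_p)$ or $z_0(\sigma_p)$ respectively. The upper left $2\times2$ block thus kills all relators, which shows that the factor (i) factors through $G$. By $(*)$, $z_0$ vanishes on $g_1,g_2,g_3$, so the corner is additive there. Hence
\[ \sum_{p\in m}z_0(\sigma_p)=\sum_{p\in0}z_m(\sigma_p)^\dagger. \]
The sums of $\nu_{m0}$ and of $\nu_{0m}$ over the vertices are $\sum_{p\in m}\langle z_0(\sigma_p)\rangle$ and $\sum_{p\in0}\langle z_m(\sigma_p)\rangle$. This gives the formula for these entries. By $(*)$, both $z_m(\sigma_q)$ and $z_m(\sigma_{q'})$ are multiples of $\prod_{i\in J}Y_i$.

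\emph{The entries $(m,m')$ with $m,m'\ne0$.} Work over the ring in (ii). Let $\chi:\Phi\to\F_2$ be the total exponent of $\tau_q$ and $\tau_{q'}$. After adjoining the variable $Y_0$, the cocycle attached to $m'$ becomes $z_{m'}+Y_0\tilde z$. The sum of $\nu_{mm'}$ over the vertices is $\sum_{p\in m}\langle\tilde z(\sigma_p)\rangle$. The function $z'=\tilde z+z_{m'}\chi$ satisfies
\[ z'(gg')=z'(g)+\varphi(g)z'(g')+z_{m'}(g)\chi(g'). \]
So there is a homomorphism
\[ \begin{pmatrix}1&w_m&h_{mm'}&*\\0&\varphi&z_{m'}&z'\\0&0&1&\chi\\0&0&0&1\end{pmatrix} \]
whose corner vanishes on the generators. Using $(*)$ and the maximality of $e_0$, we find the images of the relators.
\begin{itemize}
\item In position $0$, we have $\varphi=1$ and $z_{m'}=w_m=0$ at $\sigma_p$. So $r_p$ maps to the corner entry $h_{mm'}(\sigma_p)$.
\item In position $m$, we have $\varphi=1$ and $z_{m'}=\chi=0$ at $\sigma_p$. So $r_p$ maps to the corner entry $\tilde z(\sigma_p)$.
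\item In position $m'$, we have $\varphi=1$ and $w_m=\chi=0$ at $\sigma_p$. So $r_p$ maps to $1$.
\item In any other position $i$, the values of $w_m$, $z_{m'}$ and $z'$ at $\sigma_p$ are killed by $Y_i$. So $r_p$ maps to $1$.
\end{itemize}
Thus the factor (ii) factors through $G$, and $\sigma_q,\sigma_{q'}$ map into $Z_d$. Since $z'$ and $\chi$ vanish on $g_1,g_2,g_3$, the corner is additive there. We conclude that $\sum_{p\in m}\tilde z(\sigma_p)=\sum_{p\in0}h_{mm'}(\sigma_p)$, which completes (b).

\subsection*{Part (c)}
Write $[g,h]=ghg^{-1}h^{-1}$ and $\tau_m=\tau_{p_m}$. Start from $[\tau_i,\tau_{i'}]$ and take successive commutators with all $\tau_m$ for $m\ne0,l,i,i'$. Let $g$ be the conjugate of the result by $x^s$, and put $\zeta=[g,\tau_l]$. Every cocycle satisfies
\[ z([g',h])=(1-\varphi(h))z(g')+(\varphi(g')-1)z(h). \]
In the factor (i) it follows that $z_m(\zeta)=\gamma^s\prod_{m'\in J}Y_{m'}$ if $m\in\{i,i'\}$, and $z_m(\zeta)=0$ otherwise.

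Consider the factor (ii). If $l\notin\{m,m'\}$, then $w_m(g)=z_{m'}(g)=0$, so $g$ has central image and $\zeta$ maps to $1$. If $m=l$, then $\zeta$ maps to the corner entry $z_{m'}(g)$. Its top coefficient is $\gamma^s$ if $m'\in\{i,i'\}$, and $0$ otherwise. If $m'=l$, then $\zeta$ maps to the corner entry $w_m(g)$. Its top coefficient is $\gamma^{-s}$ if $m\in\{i,i'\}$, and $0$ otherwise. These are the entries of the matrix in (c). \qed

\begin{thebibliography}{FKKS26}

\bibitem[BGR84]{BGR84} Bosch S., G\"untzer U. and Remmert R.: \emph{Non-Archimedean analysis}, Springer (1984).

\bibitem[Bru67]{Bru67} Brumer A.: \emph{On the units of algebraic number fields}, Mathematika \textbf{14} (1967), 121--124.

\bibitem[CT26]{CT26} Cureton and Thorner: preprint on the quasi-Riemann hypothesis for Dedekind zeta functions (2026). The result is also stated in the introduction of \cite{Liu26}.

\bibitem[DKSS13]{DKSS13} Dvir Z., Kopparty S., Saraf S. and Sudan M.: \emph{Extensions to the method of multiplicities, with applications to Kakeya sets and mergers}, SIAM J. Comput. \textbf{42} (2013), 2305--2328.

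\bibitem[FW79]{FW79} Ferrero B. and Washington L.C.: \emph{The Iwasawa invariant $\mu_p$ vanishes for abelian number fields}, Ann. of Math. \textbf{109} (1979), 377--395.

\bibitem[FSW26]{FSW26} Frei C., Sofos E. and Widmer M.: \emph{Some applications of the quasi-Riemann hypothesis to class groups and small generators of number fields}, arXiv:2610.18491.

\bibitem[FK05]{FK05} Fukuda T. and Komatsu K.: \emph{On the Iwasawa $\lambda$-invariant of the cyclotomic $\Z_2$-extension of a real quadratic field}, Tokyo J. Math. \textbf{28} (2005), 259--264.

\bibitem[FKKS26]{FKKS26} Fukuda T., Komatsu K., Kumakawa N. and Sasaki S. (2026), as quoted in Sasaki S.: \emph{On $\Z_2$-extensions of real quadratic fields}, arXiv:2606.00482.

\bibitem[Gow07]{Gow07} Gowers W.T.: \emph{Hypergraph regularity and the multidimensional Szemer\'edi theorem}, Ann. of Math. \textbf{166} (2007), 897--946.

\bibitem[Gre76]{Gre76} Greenberg R.: \emph{On the Iwasawa invariants of totally real number fields}, Amer. J. Math. \textbf{98} (1976), 263--284.

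\bibitem[HMM05]{HMM05} Hillman J., Matei D. and Morishita M.: \emph{Pro-$p$ link groups and $p$-homology groups}, arXiv:math/0505433.

\bibitem[Iwa59]{Iwa59} Iwasawa K.: \emph{On $\Gamma$-extensions of algebraic number fields}, Bull. Amer. Math. Soc. \textbf{65} (1959), 183--226.

\bibitem[Koc02]{Koc02} Koch H.: \emph{Galois theory of $p$-extensions}, Springer (2002).

\bibitem[KP22]{KP22} Koymans P. and Pagano C.: \emph{On Stevenhagen's conjecture}, arXiv:2201.13424.

\bibitem[LO77]{LO77} Lagarias J.C. and Odlyzko A.M.: \emph{Effective versions of the Chebotarev density theorem}, in Algebraic number fields, Academic Press (1977), 409--464.

\bibitem[Liu26]{Liu26} Liu B.: \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem[Miz04]{Miz04} Mizusawa Y.: \emph{On the Iwasawa invariants of $\Z_2$-extensions of certain real quadratic fields}, Tokyo J. Math. \textbf{27} (2004), 255--261.

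\bibitem[Miz17]{Miz17} Mizusawa Y.: \emph{On pro-$p$ link groups of number fields}, arXiv:1707.00113.

\bibitem[NSW08]{NSW08} Neukirch J., Schmidt A. and Wingberg K.: \emph{Cohomology of number fields}, second edition, Springer (2008).

\bibitem[Oes82]{Oes82} Oesterl\'e J.: \emph{R\'eduction modulo $p^n$ des sous-ensembles analytiques ferm\'es de $\Z_p^N$}, Invent. Math. \textbf{66} (1982), 325--341.

\bibitem[Ope26]{Ope26} OpenAI: \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint (2026), github.com/openai/math.

\bibitem[OS26]{OS26} Ozaki M. and Saito Y.: \emph{An infinite family of cyclic fields of degree $p$ with $\lambda_p=\mu_p=0$}, arXiv:2612.25864.

\bibitem[OT97]{OT97} Ozaki M. and Taya H.: \emph{On the Iwasawa $\lambda_2$-invariants of certain families of real quadratic fields}, Manuscripta Math. \textbf{94} (1997), 437--444.

\bibitem[Pag22]{Pag22} Pagani L.: \emph{Greenberg's conjecture for real quadratic fields and the cyclotomic $\Z_2$-extensions}, Math. Comp. \textbf{91} (2022).

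\bibitem[Sai26]{Sai26} Saito Y.: \emph{On $\Z_2$-extensions of real quadratic fields with class group of $2$-rank three}, arXiv:2609.23063.

\bibitem[Smi22]{Smi22} Smith A.: \emph{The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I}, arXiv:2207.05674.

\bibitem[Ten15]{Ten15} Tenenbaum G.: \emph{Introduction to analytic and probabilistic number theory}, third edition, Amer. Math. Soc. (2015).

\end{thebibliography}
\end{document}
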